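# Equilibrium states of the massive sine-Gordon model for all $a^2<8\pi$, at every mass, coupling and temperature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct real-time thermal states of the massive sine-Gordon model on two-dimensional Minkowski space, with ultraviolet and adiabatic cutoffs removed, in the whole subcritical range $a^2<8\pi$. The positive mass, the real coupling and the positive temperature are arbitrary. The limit satisfies the KMS condition and Einstein causality, clusters in space, and is non-Gaussian at every nonzero coupling.

## 1. Results

We set $\hbar=1$ and consider the Lagrangian
$$-\tfrac12(\partial\varphi)^2-\tfrac12m^2\varphi^2+\lambda\cos(a\varphi+\theta).$$
We take $\lambda\ge0$; the choice $\theta=\pi$ gives the other sign. The model is ultraviolet finite for $a^2<4\pi$ and superrenormalizable for $a^2<8\pi$.

### Previous results

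Bahns, Pinamonti and Rejzner [BPR, Theorem 5.3] constructed the adiabatic limit of the Lorentzian thermal state for $a^2<4\pi$. Their proof requires $m$ to be sufficiently large. I know of no construction of this state for $a^2\ge4\pi$, and the recent application [DA] is restricted to $a^2<4\pi$ for that reason.

More is known in Euclidean signature.

- In finite volume, the measure has been constructed for all $a^2<8\pi$ by Pelaič [Pe] and by Bonnefont, Rajamäki and Vargas [BRV]. See also [DH, Me].
- On the plane, Gubinelli and Meyer [GM] treat $a^2<6\pi$. They prove the Osterwalder–Schrader axioms and non-Gaussianity at small coupling.
- Radu [Ra] proves a log-Sobolev inequality for $a^2<8\pi$, uniform in the volume at small coupling.

The preprint [Bh] concerns a different model: the vacuum theory at $a^2=8\pi$ without a mass term.

### The theorem

Let $\varphi$ be the time-zero field in the free KMS representation at inverse temperature $\beta$. Fix an even probability density $r\in C_c^\infty(-1,1)$. Put $r_\epsilon=\epsilon^{-1}r(\cdot/\epsilon)$ and $\varphi_\epsilon=r_\epsilon*\varphi$. The normal-ordered interaction is
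$$K=-\lambda c_\epsilon\int h(x)\cos(a\varphi_\epsilon(x)+\theta)\,dx,\qquad c_\epsilon=e^{\frac{a^2}{2}\langle\varphi_\epsilon(0)^2\rangle_{\rm vac}}\asymp\epsilon^{-a^2/4\pi}.$$
Here $h$ is measurable and $1_{[-L_-,L_+]}\le h\le1_{[-L_--1,L_++1]}$. We write $h\to1$ when $L_\pm\to\infty$.

Since $K$ is bounded, Araki's perturbation theory [Ar] gives a dynamics $\tau^{\epsilon,h}$ and a $\beta$-KMS state $\omega^{\epsilon,h}$. For real $f_j\in C_c^\infty(\mathbb R)$ let
$$W^{\epsilon,h}(t_1,f_1;\dots;t_n,f_n)=\omega^{\epsilon,h}\Big(\tau^{\epsilon,h}_{t_1}(e^{i\varphi(f_1)})\cdots\tau^{\epsilon,h}_{t_n}(e^{i\varphi(f_n)})\Big).$$

**Theorem.** *Let $0<a^2<8\pi$, $m>0$, $0<\beta<\infty$, $\lambda\ge0$ and $\theta\in\mathbb R$. Then*
$$W=\lim_{h\to1}\lim_{\epsilon\to0}W^{\epsilon,h}$$
*exists, locally uniformly in the times, and does not depend on $r$ or on the choice of cutoffs $h$. These limits are the correlation functions of a faithful normal state $\omega$ on a von Neumann algebra $\mathcal M$ generated by unitaries $e^{i\Phi(t,f)}$. Space-time translations act continuously on $\mathcal M$ by automorphisms $\tau_{t,x}$, and the following hold.*

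*(a) The state $\omega$ is translation invariant and is $\beta$-KMS for $\tau_{t,0}$.*

*(b) The operators $e^{i\Phi(t,f)}$ and $e^{i\Phi(s,g)}$ commute if $\operatorname{dist}(\operatorname{supp}f,\operatorname{supp}g)>|t-s|$.*

*(c) For all $A,A'\in\mathcal M$, $\omega(A\,\tau_{0,x}A')\to\omega(A)\omega(A')$ as $|x|\to\infty$. At equal or imaginary times, both the clustering and the convergence as $h\to1$ are exponentially fast (Proposition 6).*

*(d) If $\lambda>0$, the imaginary-time process of $\omega$ is not Gaussian.*

The range $4\pi\le a^2<8\pi$ is new, and no parameter has to be small or large. Section 9 also removes the large-mass assumption from the exact statement of [BPR]. I make no claim about $m=0$, about $\beta=\infty$, or about uniqueness among all KMS states.

### Method and credits

The main new step is Proposition 4. It shows that the finite-volume measure is equivalent, uniformly in $\epsilon$, to the law of a field with a finite range of dependence. This gives an $\epsilon$-independent spectral gap for the spatial transfer operator.

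The exchange of space and imaginary time is due to Høegh-Krohn [HK]; see also [GJ]. Related spectral results for $\varphi^4_3$ are in [BG]. I also use the following known ideas:

- the flow equation [BK] and finite-range decompositions [Ba];
- complex shifts for charged terms and parity for neutral terms, as in [DH];
- martingale representations of approximate flows [LRV, GM, Me];
- Coulomb gas positivity and Ginibre's duplicate variables, as in [FP];
- the commutator method of [NRSS].

## 2. Euclidean setting

Put $\alpha=a^2/4\pi$ and $\delta=2-\alpha>0$. Fix an integer $N\ge4/\delta$, and assume $\epsilon<\min(1,\beta/4)$. From now on $\varphi$ denotes the shifted field $\varphi+\theta/a$. This only multiplies the correlation functions by fixed phases.

Let $S_\beta=\mathbb R/\beta\mathbb Z$. Let $\mathbb X$ be the cylinder $S_\beta\times\mathbb R$ or a long torus $S_\beta\times(\mathbb R/L\mathbb Z)$, with points $z=(u,x)$. Let $\mu_\theta$ be the Gaussian measure with covariance $G=(-\Delta+m^2)^{-1}$ and mean $\theta/a$. Define
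$$V(\phi)=\lambda c_\epsilon\int_{\mathbb X}h(x)\cos\big(a\,\rho_\epsilon*\phi(z)\big)\,dz,\qquad d\nu_{\epsilon,h}=\frac{e^V d\mu_\theta}{\mu_\theta(e^V)}.$$
We allow two mollifiers: $\rho_\epsilon=\delta_0\otimes r_\epsilon$ and $\rho_\epsilon=r_\epsilon\otimes\delta_0$.

A *local observable* is a bounded continuous function of finitely many variables $\phi(f)$, where each $f$ is a compactly supported finite signed measure with $\langle f,Gf\rangle<\infty$.

We use two standard facts.

**(A)** [Ar] In a $\beta$-KMS $W^*$-dynamical system with unitaries $A_j$, the function $\omega(\tau_{t_1}A_1\cdots\tau_{t_n}A_n)$ extends continuously to the tube
$$\operatorname{Im}t_1\le\dots\le\operatorname{Im}t_n\le\operatorname{Im}t_1+\beta.$$
The extension is analytic in the interior and bounded by $1$.

**(B)** [KL, GJ] At $t_j=iu_j$, the extension of $W^{\epsilon,h}$ equals $\nu_{\epsilon,h}\big(\prod_je^{i\phi(\delta_{u_j}\otimes f_j)}\big)$, computed on the cylinder with the first mollifier.

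### Scale decomposition

Choose a real even $w$ with $\hat w\in C_c^\infty(-1,1)$ and $\int_0^\infty y\,w(y)^2dy=1$. Put $q_t=e^{-t}w(e^{-t}G^{-1/2})$, so that $G=\int_{\mathbb R}q_t^2\,dt$.

By finite propagation speed for $\cos(sG^{-1/2})$, the kernel of $q_t$ is supported in $|z|\le e^{-t}$. Its Fourier representation gives, for $t\ge0$,
$$|\nabla^jq_t|\le C_je^{(1+j)t},\qquad(q_t*q_t)(0)=\tfrac1{2\pi}+O(e^{-2t}).\tag{1}$$

Let $B$ be a cylindrical Brownian motion on $L^2(\mathbb X)$. Put $\zeta_t=\int_0^tq_s\,dB_s$ and $\zeta=\zeta_\infty$. The covariance $G'$ of $\zeta$ has range $2$. Its symbol is comparable to that of $G$, and the symbol of $G-G'$ decreases rapidly.

Hence there is a smooth stationary Gaussian field $\xi$, independent of $B$, with covariance $(G-G')/G'^2$ and a suitable constant mean, such that
$$\zeta+G'\xi\ \text{ has law }\mu_\theta.\tag{2}$$

In Sections 3 and 4, $h$ is any measurable function with values in $[0,1]$ and support in a fixed compact interval. On a torus, $h=1$ is allowed. Let $\Lambda$ be a fixed compact strip containing a sufficiently large neighbourhood of that support, or the whole torus. Supremum norms are taken over $\Lambda$, and
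$$|\phi|_t=\|\phi\|_\infty+e^{-t}\|\nabla\phi\|_\infty,\qquad T=\log(1/\epsilon),\qquad\ell_t=\max(e^{-t},\epsilon).$$
Constants $C,c>0$ may depend on $\Lambda$ and on the model parameters. They do not depend on $\epsilon$, $h$ or the scale variables. In these two sections they are uniform for bounded $\lambda$, and we allow $\lambda<0$ until Lemma 3.

## 3. Perturbation theory to order $N$

Let $U_t^n(\phi)$ be $1/n!$ times the $n$-th cumulant of $V(\phi+\zeta-\zeta_t)$. Explicitly,
$$U^n_t(\phi)=(\lambda c_\epsilon)^n\sum_{\sigma\in\{\pm1\}^n}\int\kappa_t(\sigma;z_1,\dots,z_n)\prod_{j=1}^nh(x_j)\,e^{ia\sigma_j\rho_\epsilon*\phi(z_j)}\,dz_j.\tag{3}$$
Here $2^nn!\,\kappa_t$ is the joint cumulant of the variables $e^{ia\sigma_j\rho_\epsilon*(\zeta-\zeta_t)(z_j)}$. So $\kappa_t$ is bounded, translation invariant and even in $\sigma$. By independence, it vanishes unless the points have diameter at most $4(n-1)\ell_t$.

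Let $b_t^n(z;\phi)$ be the derivative of $U_t^n$ at $\phi$ in the direction $q_t(\cdot-z)$. It is odd in $\phi$. It depends only on $\phi$ and $h$ within distance $4n\ell_t$ of $z$, and vanishes if $h=0$ there.

Write $P_{t,s}F(\phi)=\mathbb EF(\phi+\zeta_s-\zeta_t)$ and $\mathcal L_tF=\frac12\int F''[q_t(\cdot-z),q_t(\cdot-z)]\,dz$. Then $(\partial_t+\mathcal L_t)P_{t,\infty}e^V=0$. Expanding $\log P_{t,\infty}e^V$ in $\lambda$ gives
$$(\partial_t+\mathcal L_t)U_t^n=-\tfrac12\sum_{j=1}^{n-1}\langle b_t^j,b_t^{n-j}\rangle.\tag{4}$$

We write $F=O_{z,t}(A)$ if $F=\sum_{|p|\le C}F_p$, where the $F_p$, $p\in\mathbb Z$, are entire functionals of complex $C^1$ fields with two properties. First, $F_p(\phi+c)=e^{iapc}F_p(\phi)$ for constants $c$. Second,
$$|F_p(\phi)|\le CA\,|e^{iap\phi(z)}|\exp\Big(Ce^{-t}\sup_{|z'-z|\le Ce^{-t}}|\nabla\phi(z')|\Big).$$
We call $p$ the charge. The sizes $A$ multiply when functionals are multiplied.

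**Lemma 1.** *If $F=O_{z,s}(A)$ is even and $0\le t\le s$, then*
$$P_{t,s}F-(P_{t,s}F_0)(0)=O_{z,t}\big(Ae^{-\alpha(s-t)}\big).$$

*Proof.* Let $\eta=\zeta_s-\zeta_t$, with covariance kernel $\Gamma$. By (1),
$$\Gamma(0)=\frac{s-t}{2\pi}+O(1),\qquad|\nabla\Gamma|\le Ce^s,\qquad\mathbb E|\nabla^j\eta|^2\le C_je^{2js}\quad(j\ge1).$$
By Sobolev embedding and Gaussian concentration, $e^{-s}\sup_{|z'-z|\le Ce^{-s}}|\nabla\eta|$ has uniformly bounded exponential moments of every order.

For $p\ne0$, write $F_p=e^{iap\phi(z)}\tilde F$. The Cameron–Martin formula, continued analytically in the size of the shift, gives
$$P_{t,s}F_p(\phi)=e^{iap\phi(z)}\,e^{-a^2p^2\Gamma(0)/2}\;\mathbb E\tilde F\big(\phi+\eta+iap\,\Gamma(\cdot-z)\big).$$
The middle factor is at most $Ce^{-\alpha(s-t)}$. The field $\eta$ and the shift cost only a constant.

For $p=0$, the function $g(y)=P_{t,s}F_0(y\phi)$ is even and entire in $y$. On $|y|=2e^{s-t}$ it is bounded by $CA\exp(Ce^{-t}\sup|\nabla\phi|)$, with the supremum over the same ball. Since $g-g(0)$ vanishes to second order, Schwarz's lemma gives $g(1)-g(0)$ the extra factor $e^{-2(s-t)}\le e^{-\alpha(s-t)}$. ∎

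**Lemma 2.** *Let $n\le N$, let $\phi$ be real, and let $\chi$ be complex with $|\chi|_t\le1$. Then*
$$|b^n_t(z;\phi+\chi)|\le C|\lambda|^n\,e^{-t}\ell_t^{\,n\delta-2}\exp\big(C1_{t\le T}\,e^{-t}\|\nabla\phi\|_\infty\big).\tag{5}$$
*As $\epsilon\to0$, $b_t^n(z;\cdot)$ converges pointwise. The limit does not depend on $r$ or on the choice of mollifier.*

*Proof.* By homogeneity take $\lambda=1$. For $t\ge T$, use (3) and $\|\rho_\epsilon*q_t\|_1\le Ce^{-t}$. This gives the bound $Ce^{-t}\epsilon^{2(n-1)-n\alpha}$, which is (5).

For $t\le T$ we prove by induction on $n$ that $b_t^n(z)=O_{z,t}(e^{(1-n\delta)t})$. By (4),
$$U_t^n=P_{t,T}U_T^n+\tfrac12\sum_{j=1}^{n-1}\int_t^T\!ds\int dz'\,P_{t,s}\big[b_s^j(z')\,b_s^{n-j}(z')\big].\tag{6}$$
Fixing $z_1=z'$ in (3) writes $U_T^n$ as a $z'$-integral of even functionals that are $O_{z',T}(e^{(2-n\delta)T})$. By induction, the products in (6) are even and are $O_{z',s}(e^{(2-n\delta)s})$.

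Note that $2-n\delta-\alpha=-(n-1)\delta$. By Lemma 1, each integrand in (6) is therefore a constant plus
$$O_{z',t}\big(e^{(2-n\delta)t}\,e^{-(n-1)\delta(s-t)}\big),\tag{7}$$
with $s=T$ for the first term.

Now differentiate in the direction $q_t(\cdot-z)$. The constants disappear. Only points with $|z'-z|\le Ce^{-t}$ contribute, which gives a factor $Ce^{-2t}$. Cauchy's estimate costs $|q_t|_t\le Ce^t$. The $s$-integral is present only for $n\ge2$, and then converges. This closes the induction.

For convergence, note that $U_t^1=\lambda c_{\epsilon,t}\int h\cos(a\rho_\epsilon*\phi)$ with $c_{\epsilon,t}\to e^{a^2g_t(0)/2}$. Here $g_t$ is the planar Green function minus the kernel of $\int_t^\infty q_s^2ds$, and it is continuous near $0$.

For $n\ge2$, the contribution of the first term in (6) tends to zero by (7). The contribution of the second converges by induction. Indeed, the bounds above justify dominated convergence in $P_{t,s}$, in Cauchy's integral, and in $z'$ and $s$. ∎

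Put $U_t=\sum_{n\le N}U_t^n$ and $b_t=\sum_{n\le N}b^n_t$. The vacuum counterterm is $E_\epsilon=U_0(0)$. By (4),
$$(\partial_t+\mathcal L_t)U_t+\tfrac12\|b_t\|_2^2=S_t:=\tfrac12\sum_{i,j\le N,\ i+j>N}\langle b_t^i,b_t^j\rangle.\tag{8}$$
For odd $n$ all charges are odd, so no constants were subtracted to obtain (7). Hence, uniformly in $\epsilon$,
$$E_\epsilon(\lambda)-E_\epsilon(-\lambda)=2\lambda\beta c_{\epsilon,0}\int h\,dx+O(\lambda^3).\tag{9}$$

## 4. A finite-range representation

Let $M_t=e^{-t}\ell_t^{\delta/2-2}$. For real fields, let $\hat b_t$ be $b_t$ truncated pointwise to $[-M_t,M_t]$.

Divide $[0,\infty)$ into the intervals $I_j=[j,j+1)$ for $0\le j<\lceil T\rceil$, and a last interval $I_j=[j,\infty)$ for $j=\lceil T\rceil$. Start from $\psi_0=0$ and perform exactly $N$ Picard iterations on each $I_j$:
$$\psi_t^{(0)}=\psi_j+\zeta_t-\zeta_j,\qquad\psi_t^{(i+1)}=\psi_t^{(0)}+\int_j^tq_s\hat b_s(\psi_s^{(i)})\,ds,\qquad\psi_t=\psi_t^{(N)}.$$
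Then $\psi_t=\zeta_t+\int_0^tq_sv_s\,ds$, where $v_s=\hat b_s(\psi_s^{(N-1)})$.

For $s\le t$ we have $|q_sf|_t\le Ce^{-s}\|f\|_\infty$, and also $e^{-s}M_s\le e^{-\delta s/2}$. Therefore
$$|\psi_t^{(i)}-\zeta_t|_t\le C,\tag{10}$$
and $\psi=\psi_\infty$ differs from $\zeta$ by a uniformly bounded continuous function.

Each iteration on $I_j$ increases the range of dependence by at most $(4N+1)\ell_j$, and $\sum_{j\le\lceil T\rceil}\ell_j\le3$. So there is $R=R(N)\ge 4N$ with the following property.

**(L)** *The restriction of $\psi$ to a set depends only on $B$ and $h$ within distance $R$ of that set. The rule is translation covariant, does not involve $\theta$, and is the same on the cylinder and on tori of length at least $4R$.*

For fixed $\epsilon$, $\int_0^\infty\|v_t\|_2^2dt$ is bounded. By Girsanov's theorem, $(\psi_t)$ has the law of $(\zeta_t)$ under the weight $\exp(-\int\langle v,dB\rangle-\frac12\int\|v\|_2^2)$.

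By (3), Itô's formula applies to $U_t(\psi_t)$, and $U_t(\psi_t)\to V(\psi)$ as $t\to\infty$. With (8) this gives
$$V(\psi)=E_\epsilon+\int_0^\infty\big(S_t-\tfrac12\|b_t\|_2^2+\langle b_t,v_t\rangle\big)dt+\int_0^\infty\langle b_t,dB_t\rangle,$$
where $S_t$ and $b_t$ are evaluated at $\psi_t$. Put $y_t=b_t(\psi_t)-v_t$. For every nonnegative path functional $F$ we obtain
$$e^{-E_\epsilon}\,\mathbb E\big[F(\zeta_\cdot)e^{V(\zeta)}\big]=\mathbb E\big[F(\psi_\cdot)D\big],\tag{11}$$
where
$$D=\exp\Big(\int_0^\infty S_t(\psi_t)\,dt+\int_0^\infty\langle y_t,dB_t\rangle-\tfrac12\int_0^\infty\|y_t\|_2^2\,dt\Big).$$

### Small fields

Let
$$Q(\zeta)=\sup_{t\ge0}\big(e^{-t}\|\nabla\zeta_t\|_\infty-t^{2/3}\big).$$
Let $\sigma_k$ be the first time the bracket exceeds $k$. Write $C_k$ for any bound of the form $Ce^{Ck}$. We claim that for $t<\sigma_k$,
$$|S_t(\psi_t)|\le C_k\lambda^2e^{-2t},\qquad\|y_t\|_\infty\le C_k|\lambda|e^{-t}.\tag{12}$$

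For fields within $|\cdot|_t$-distance $C$ of $\zeta_t$, the exponential in (5) is at most $C_k\ell_t^{-\delta/4}$. The bound on $S_t$ follows from (10) and $N\delta\ge4$.

On the same set of fields, $|b_t|$ is at most $C_k|\lambda|M_t\ell_t^{\delta/4}$. By Cauchy's estimate, so is its Lipschitz constant for $|\cdot|_t$. Each Picard iteration on $I_j$ therefore gains a factor $C_ke^{-\delta j/2}$, and
$$|\psi_t^{(N)}-\psi_t^{(N-1)}|_t\le C_k\ell_t^{N\delta/2}.$$
The truncation error satisfies
$$|b_t-\hat b_t|\le|b_t|\,(|b_t|/M_t)^{2N}\le C_k|\lambda|M_t\ell_t^{N\delta/2}.$$
Since $M_t\ell_t^{N\delta/2}\le e^{-t}$, these two estimates prove (12).

### Large fields

Let $Z'(g)=\mathbb Ee^{V(\zeta+g)}$.

**Lemma 3.** *For $\lambda\ge0$ and real continuous $g$,*
$$Z'(g)\le Z'(0),\qquad\mathbb E\big[e^{V(\zeta+g)}1_{Q(\zeta)>k}\big]\le Ce^{-ck^2}Z'(0).$$

*Proof.* Expand $e^V$ and write each cosine as a sum of two exponentials. Centred Gaussian characteristic functions are positive, so
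$$Z'(g)=Z'(0)\,\mathbf E\,e^{i\varrho(g)},\tag{13}$$
where $\mathbf E$ is expectation for a probability law $\mathbf P$ on finite charge configurations $\varrho=a\sum_j\sigma_j\rho_\epsilon(\cdot-z_j)$. This proves the first bound.

Let $Y$ be a real linear combination of components of variables $\nabla\zeta_t(z)$. By Cameron–Martin,
$$\mathbb E\big[e^Ye^{V(\zeta+g)}\big]=e^{\mathbb EY^2/2}\,Z'(g+\mathbb E[Y\zeta])\le e^{\mathbb EY^2/2}Z'(0).$$
Thus, under the subprobability measure $e^{V(\zeta+g)}\mathbb P/Z'(0)$, every such $Y$ satisfies the Gaussian tail bound $2\exp(-s^2/2\mathbb EY^2)$ at level $s$.

For each $j\ge0$, cover $[j,j+1]\times\Lambda$ by $O(e^{2j})$ cells of spatial side $e^{-j}$. Rescale a cell to the unit cube. There $e^{-t}\nabla\zeta_t(z)$ has bounded variance, and the variance of an increment is at most $C$ times the distance.

Dyadic chaining uses only the tail bounds just obtained. It shows that the supremum over a cell exceeds $s$ with measure at most $Ce^{-cs^2}$. Finally, $\sum_je^{2j}e^{-c(k+j^{2/3})^2}\le Ce^{-ck^2}$. ∎

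Taking $\lambda=0$ also gives $\mathbb P(Q(\zeta)>k)\le Ce^{-ck^2}$.

**Proposition 4.** *There are strictly positive random variables $\tilde D$ such that, for bounded measurable functions $F$ of the field in $\Lambda$,*
$$e^{-E_\epsilon}\mu_\theta(Fe^V)=\mathbb E[F(\psi)\tilde D].\tag{14}$$
*As $\epsilon$ and $h$ vary, the family $\tilde D$ is uniformly integrable and $\log\tilde D$ is tight.*

*For fixed $h$, as $\epsilon\to0$, $\tilde D$ converges in $L^1$ to a strictly positive limit, and $\psi-\zeta$ converges uniformly almost surely. Hence $\nu_{\epsilon,h}$ converges on local observables to a law $\nu_h$ that does not depend on the mollifier.*

*Proof.* By (12), $\mathbb E[D^21_{Q(\zeta)\le k}]\le e^{C_k}$, and $\log D$ is tight. By (10), $Q(\zeta)>k$ implies $Q(\psi)>k-C$. So (11) and Lemma 3 give
$$\mathbb E[D1_{Q(\zeta)>k}]\le Ce^{-ck^2}\,\mathbb ED.\tag{15}$$
For each $\epsilon$, $\mathbb ED=e^{-E_\epsilon}Z'(0)$ is finite. Choosing $k$ so that the prefactor in (15) is at most $1/2$ gives $\mathbb ED\le C$. Then (15) and the $L^2$ bound give uniform integrability of $D$.

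Let $\bar\xi$ be $\xi$ times the indicator of the $2$-neighbourhood of $\Lambda$. Put
$$J=\exp\big(\psi(\bar\xi)-\tfrac12\langle\bar\xi,G'\bar\xi\rangle\big),\qquad\tilde D=DJ.$$
Equation (14) follows from (2), Cameron–Martin conditionally on $\xi$, and (11). The same formulas and $Z'(g)\le Z'(0)$ give
$$\mathbb E[DJ\mid\xi]\le C,\qquad\mathbb E[DJ^2\mid\xi]\le Ce^{\langle\bar\xi,G'\bar\xi\rangle}.$$
By Cauchy–Schwarz, for every event $\mathcal S$ and every $A>0$,
$$\mathbb E[\tilde D1_{\mathcal S}]\le C(A)\,\mathbb E[D1_{\mathcal S}]^{1/2}+C\,\mathbb P(\sup|\bar\xi|>A).$$
So $\tilde D$ is uniformly integrable. Tightness of $\log J$ follows from (10).

Finally, Lemma 2, the Lipschitz bounds and dominated convergence show, by induction on $j$ and $i$, that each $\psi_t^{(i)}$ converges in $C^1(\Lambda)$. Hence $v_t$, $y_t$ and $S_t(\psi_t)$ converge. Also $\psi-\zeta$ converges uniformly, because $\|q_tv_t\|_\infty\le Ce^{-\delta t/2}$.

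By (12), the integrals in $D$, stopped at $\sigma_k$, converge in $L^2$. Letting $k\to\infty$ shows that $\log\tilde D$ converges in probability. Uniform integrability gives convergence of $\tilde D$ in $L^1$. ∎

## 5. A uniform gap and the adiabatic limit

In this section we use the second mollifier, which acts along $S_\beta$. We recall the standard transfer formalism [HK, GJ].

On the cylinder, $x\mapsto\phi(\cdot,x)$ is a reversible Ornstein–Uhlenbeck process under $\mu_\theta$. Call its invariant law $\Pi_\theta$ and its semigroup $e^{-xH_0}$. The operator $H_0$ is the free Hamiltonian on the circle, and $e^{-xH_0}$ is trace class for $x>0$.

Put $L_0=4R$. By (3), on a torus of length $L\ge L_0$ with $h=1$ we have $E_\epsilon=L\mathfrak e_\epsilon$, where $\mathfrak e_\epsilon$ does not depend on $L$. Define the bounded perturbation
$$H=H_0-\lambda c_\epsilon\int_{S_\beta}\cos(a\,r_\epsilon*\phi(u))\,du+\mathfrak e_\epsilon.$$
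The Feynman–Kac formula on the torus reads
$$\operatorname{Tr}\big(F_1e^{-xH}F_2e^{-(L-x)H}\big)=\operatorname{Tr}(e^{-LH_0})\,e^{-E_\epsilon}\mu_\theta\big(F_1(\phi(\cdot,0))\,F_2(\phi(\cdot,x))\,e^V\big).\tag{16}$$

Let $\Pi$ be the law of $\psi(\cdot,0)$ when $h=1$ on $[-R,R]$. By (L), it depends on $\epsilon$, but not on $\theta$, on the geometry, or on the rest of $h$. By (14), it is equivalent to $\Pi_\theta$.

We transport all operators to $L^2(\Pi)$ by multiplication with $(d\Pi_\theta/d\Pi)^{1/2}$. This preserves positivity and multiplication operators. Call a family of functions $g\in L^2(\Pi)$, indexed by $\epsilon$ and possibly by $h$, *tame* if the family $g^2$ is uniformly integrable.

**Lemma 5.** *The ground-state energy $\mathcal E_\epsilon(\theta)$ of $H$ is bounded in $\epsilon$. The operator $\bar H=H-\mathcal E_\epsilon(\theta)$ has a simple normalized ground state $\Omega\ge0$ and a gap at least $\gamma>0$, independent of $\epsilon$. The family $\Omega$ is tame. Every tame family $g\ge0$ with norms bounded below satisfies $\langle g,\Omega\rangle\ge c>0$.*

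*Proof.* The Hilbert–Schmidt operator $\mathcal T=e^{-L_0H}$ has a symmetric nonnegative kernel, which we also call $\mathcal T$.

On the torus of length $2L_0$, the variables $X_1=\psi(\cdot,0)$ and $X_2=\psi(\cdot,L_0)$ are independent with law $\Pi$, by (L). Comparing (14) and (16) gives
$$\mathcal T(X_1,X_2)^2=\operatorname{Tr}(e^{-2L_0H_0})\;\mathbb E[\tilde D\mid X_1,X_2].$$
Conditional expectation preserves uniform integrability. It also satisfies
$$\mathbb P\big(\mathbb E[\tilde D\mid X_1,X_2]<\eta^2\big)\le\mathbb P(\tilde D<\eta)+\eta.$$
So the squared kernels are uniformly integrable, and
$$\lim_{\eta\downarrow0}\,\sup_\epsilon\,(\Pi\otimes\Pi)(\mathcal T<\eta)=0.$$

If $g\ge0$ is tame with norms bounded below, then $\Pi(g\ge c)\ge c$ for some $c>0$. For two such families $g,g'$, the kernel is bounded below on at least half of the product of these level sets. Hence
$$\langle g,\mathcal Tg'\rangle\ge c.\tag{17}$$

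Taking $g=g'=1$ shows that the top eigenvalue $\tau_0$ lies in $[c,C]$. It has a normalized eigenvector $\Omega\ge0$. Any normalized eigenvector $f$ with eigenvalue at least $\tau_0/2$ satisfies
$$|f|^2\le4\tau_0^{-2}\int\mathcal T(\cdot,X)^2\,\Pi(dX).$$
Such eigenvectors are therefore tame. The overlap bound follows from (17), since $\langle g,\Omega\rangle=\tau_0^{-1}\langle g,\mathcal T\Omega\rangle$.

Let $f\perp\Omega$ be a real normalized eigenvector with eigenvalue $\tau_1\ge\tau_0/2$. Write $f=f_+-f_-$, and assume $\|f_+\|^2\ge1/2$ by symmetry. Then
$$\|f_-\|\ge\langle f_-,\Omega\rangle=\langle f_+,\Omega\rangle\ge c.$$
By (17),
$$\tau_0\ge\langle|f|,\mathcal T|f|\rangle=\tau_1+4\langle f_+,\mathcal Tf_-\rangle\ge\tau_1+c.$$
This proves simplicity and the uniform gap. ∎

**Proposition 6.** *There is a translation-invariant law $\nu$ on the cylinder such that, for local observables $F$ in the strip $|x|\le l$,*
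$$|\nu_h(F)-\nu(F)|\le C\|F\|_\infty\,e^{-\gamma(\min(L_-,L_+)-l)}.\tag{18}$$
*For local observables $F,F'$ in two strips a distance $d$ apart,*
$$|\nu(FF')-\nu(F)\nu(F')|\le\|F\|_\infty\|F'\|_\infty\,e^{-\gamma d}.\tag{19}$$
*Under $\nu_h$ and $\nu$, the variable $\phi(f)$ is continuous in probability under translations of $f$.*

*Proof.* Let $V_+$ be the part of $V$ in $x\ge L_+-R$. Let $g_+$ be the conditional expectation of $e^{V_+}$ given $\phi(\cdot,L_+-R)$, transported to $L^2(\Pi)$ and normalized. Define $g_-$ symmetrically.

By the Markov property and reflection, $g_+^2\Pi$ is the law of $\phi(\cdot,0)$ under $\nu_{\epsilon,h'}$, where $h'(x)=h(L_+-R+|x|)$. This cutoff equals $1$ on $[-R,R]$ and vanishes outside $[-R-1,R+1]$. Proposition 4 therefore shows that $g_+$ is tame, uniformly in $h$. The same holds for $g_-$. By Lemma 5, $\langle g_\pm,\Omega\rangle\ge c$.

For $L_\pm\ge R+l$, the Feynman–Kac formula gives
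$$\nu_{\epsilon,h}(F)=\frac{\langle g_-',\hat Fg_+'\rangle}{\langle g_-',e^{-2l\bar H}g_+'\rangle},\qquad g_\pm'=e^{-(L_\pm-R-l)\bar H}g_\pm.\tag{20}$$
Here $\hat F$ is the Feynman–Kac operator for $e^{-2l\bar H}$ with $F$ inserted. It satisfies $|\hat Fg|\le\|F\|_\infty e^{-2l\bar H}|g|$, so $\|\hat F\|\le\|F\|_\infty$.

Let $\nu_\epsilon(F)=\langle\Omega,\hat F\Omega\rangle$ be the stationary ground-state process. The gap and the overlap bounds give (18) for $\nu_{\epsilon,h}$ and $\nu_\epsilon$, uniformly in $\epsilon$. The gap also gives (19) for $\nu_\epsilon$.

Since $\nu_{\epsilon,h}(F)$ converges for every $h$, it follows that $\nu_\epsilon(F)$ is Cauchy. Call its limit $\nu(F)$. Both bounds pass to the limit.

By (18), $\nu_h\to\nu$ in total variation on each strip, so $\nu$ is a probability law. It remains to check continuity in probability for $\nu_h$. This follows from the limit of (14), because $\psi$ is $\zeta$ plus a continuous function. ∎

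## 6. Real times

**Lemma 7.** *Let $(\mathcal M_k,\tau^k,\omega_k)$ be $\beta$-KMS systems with unitaries $A_{k,1},\dots,A_{k,n}$, and let $W_k$ be the functions in (A). Assume:*

1. *$W_k(iu)$ converges for $0<u_1<\dots<u_n<\beta$.*
2. *For each $j$, $\omega_k(A_{k,j}^*\tau^k_{iu}A_{k,j})$ converges on $(0,\beta)$ to a function $s_j(u)$ with $s_j(0+)=1$.*

*Then $W_k$ converges locally uniformly on $\mathbb R^n$ and on the open tube. Each of the two limits determines the other, through (22) below.*

*Proof.* Vitali's theorem gives convergence in the open tube to a bounded analytic function $\tilde W$.

Let $\Omega_k$ be the KMS vector, and let $p_k$ be the spectral measure of the Liouvillean in $A_{k,j}\Omega_k$. For $0<u<\beta/2$,
$$\int(1-e^{-uE})^2\,p_k(dE)\longrightarrow1-2s_j(u)+s_j(2u).$$
The integrand is at least $(1-e^{-1})^2$ for $|E|\ge1/u$. So the $p_k$ are tight, and $\|(\tau^k_tA_{k,j}-A_{k,j})\Omega_k\|\to0$ as $t\to0$, uniformly in $k$.

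Let $A$ be any time translate of $A_{k,j}$, and let $\eta>0$. Averaging $A$ in time against a narrow Gaussian gives an entire element $A_\eta$ with $\|(A-A_\eta)\Omega_k\|\le\eta$. The width can be chosen independently of $k$.

By modular theory, $A_\eta\Omega_k=A'\Omega_k$ for some $A'$ in the commutant with $\|A'\|=\|\tau^k_{i\beta/2}(A_\eta^*)\|\le C_\eta$. Thus, for all $X\in\mathcal M_k$,
$$\|XA\Omega_k\|\le\eta\|X\|+C_\eta\|X\Omega_k\|.\tag{21}$$
By iteration, (21) also holds for products of at most $n$ such unitaries, with another $C_\eta$. Taking $X=\tau^k_tA_{k,j}-\tau^k_{t'}A_{k,j}$ shows that the $W_k$ are equicontinuous on $\mathbb R^n$.

Let $W$ be a locally uniform limit point, and let $g$ be any translate of $\exp(-\sum t_j^2)$. Shifting the contour for $W_k$ and passing to the limit gives
$$\int W(t)g(t)\,dt=\int\tilde W(t+iu)\,g(t+iu)\,dt.\tag{22}$$
Gaussian convolution is injective on bounded functions. So $W$ and $\tilde W$ determine each other, and the limit point is unique. ∎

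**Proof of existence, (a) and (c).** Let $\mathfrak A$ be the $*$-algebra generated by unitary symbols $e^{i\Phi(t,f)}$, subject only to additivity in $f$ at each fixed $t$. Each family $W^{\epsilon,h}$ is a state on $\mathfrak A$.

By (B), Propositions 4 and 6, and Lemma 7, these states converge as $\epsilon\to0$. The limit $\omega^h$ is time invariant and continuous in the times. The KMS condition is equivalent [BR, §5.3] to
$$\int\omega(A\,\tau_tA')\,g(t)\,dt=\int\omega(\tau_t(A')A)\,g(t+i\beta)\,dt\qquad(\hat g\in C_c^\infty).$$
This identity passes to the limit by dominated convergence. By Kaplansky's density theorem, it extends to the weak closure in the GNS representation. So $\omega^h$ defines a KMS $W^*$-dynamical system. By (22), its imaginary-time functions are those of $\nu_h$.

Repeat this argument along any sequence $h\to1$, using (18). We obtain a KMS system $(\mathcal M,\tau,\omega)$ whose imaginary-time functions are those of $\nu$. Its GNS vector is separating, as for every KMS state.

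Since $\nu$ determines $\omega$, the state is independent of the cutoffs and invariant under spatial translations. The spatial translations act continuously, by continuity in probability of $\phi(f)$ and the separating property.

Finally, translate the last several test functions in $W$ to spatial infinity. By (19), the imaginary-time function tends to the product of the two separate correlation functions. Lemma 7 and (22) give the same conclusion at real times. Density extends it to all of $\mathcal M$. ∎

## 7. Einstein causality

Write $\tau=\tau^{\epsilon,h}$, and let $\tau^0$ be the free dynamics. The free commutator function has modulus
$$\tfrac12\big|J_0(m\sqrt{t^2-x^2})\big|\,1_{|x|\le|t|}\le\tfrac12\,1_{|x|\le|t|}.$$
Fix $A=e^{i\varphi(g)}$ and put $\mathcal C(s,y)=\|[\tau_s(e^{ia\varphi_\epsilon(y)}),A]\|$. This quantity is unchanged when $a$ is replaced by $-a$.

For $t\ge0$, put $F_s=\tau^0_{t-s}(e^{i\varphi(f)})$ and $X_s=\tau_s(F_s)$. In the strong sense,
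$$\dot X_s=iY_sX_s,\qquad Y_s=\tau_s(K-F_sKF_s^*).$$
Since $Y_s$ is self-adjoint and $X_s$ is unitary, variation of constants gives
$$\|[X_t,A]\|\le\|[X_0,A]\|+\int_0^t\|[Y_s,A]\|\,ds.$$
Conjugation by $F_s$ shifts $\varphi_\epsilon(y)$ by a real number of modulus at most $\frac12\int|f(x)|\,1_{|x-y|\le t-s+\epsilon}\,dx$.

Fix $d_0>0$ and let $d(x)=\min(d_0,\operatorname{dist}(x,\operatorname{supp}g))$. The Weyl relations now give
$$\|[\tau_t(e^{i\varphi(f)}),A]\|\le\int|f(x)|\Big(\|g\|_11_{d(x)\le t}+|a|\lambda c_\epsilon\int_0^t\!ds\int_{|y-x|\le t-s+\epsilon}\mathcal C(s,y)\,dy\Big)dx.\tag{23}$$

Fix $v>1$, and let
$$\mathcal C_*=\sup_{s\ge0,\;y}\mathcal C(s,y)\,e^{(d(y)-vs)/\epsilon}.$$
This is finite, because $\mathcal C\le2$ and $d$ is bounded. The function $d$ is $1$-Lipschitz, and $\int_0^\infty(s+\epsilon)e^{-(v-1)s/\epsilon}ds\le C\epsilon^2$. So the bracket in (23) is at most
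$$\big(\|g\|_1+Cc_\epsilon\epsilon^2\,\mathcal C_*\big)\,e^{(vt-d(x))/\epsilon}.$$

Taking $f=a\,r_\epsilon(\cdot-y)$ gives $\mathcal C_*\le C+Cc_\epsilon\epsilon^2\mathcal C_*$. Since $a^2<8\pi$, we have $c_\epsilon\epsilon^2\le C\epsilon^\delta\to0$. Hence $\mathcal C_*\le C$ for small $\epsilon$.

Now let $d_0=\operatorname{dist}(\operatorname{supp}f,\operatorname{supp}g)>t$, and choose $v>1$ with $vt<d_0$. Then (23) gives
$$\|[\tau_t(e^{i\varphi(f)}),e^{i\varphi(g)}]\|\le Ce^{-(d_0-vt)/\epsilon},$$
uniformly in $h$. Every limiting correlation function containing this commutator therefore vanishes. With time translation, and exchanging $f$ and $g$ if necessary, this proves (b). ∎

## 8. The limit is not Gaussian

Let $\lambda>0$ and use the second mollifier. By Lemma 5 and the bound on $\operatorname{Tr}e^{-2L_0\bar H}$,
$$\operatorname{Tr}e^{-LH}=e^{-L\mathcal E_\epsilon(\theta)}\big(1+O(e^{-\gamma L})\big)\qquad(L\ge2L_0),\tag{24}$$
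uniformly in $\epsilon$ for each $\theta$. By (16) and Proposition 4, the left side has a positive limit as $\epsilon\to0$, for each $L$. So $\mathcal E_\epsilon(\theta)$ converges to a $2\pi$-periodic function $\mathcal E(\theta)$.

**Lemma 8.** $\mathcal E(\pi)\ne\mathcal E(0)$.

*Proof.* Let $Z(\theta)=\mu_\theta(e^V)$ on the torus of length $L$, with $h=1$. By (16) and (24), it suffices to prove $Z(\pi)/Z(0)\le1-c$, uniformly for large $L$ and small $\epsilon$.

*Step 1: reduction to weak coupling in a fixed region.* We show that $Z(0)/Z(\pi)$ increases with the function $\lambda h\ge0$. Its logarithmic derivative at a point $z$ is a positive multiple of
$$\mathbb E\Big[\big(\cos a\phi_\epsilon(z)+\cos a\phi'_\epsilon(z)\big)\,e^{V(\phi)-V(\phi')}\Big],$$
where $\phi,\phi'$ are independent with law $\mu_0$ and $\phi_\epsilon=\rho_\epsilon*\phi$.

Write $a\phi_\epsilon=\eta-\eta'$ and $a\phi_\epsilon'=\eta+\eta'$. Then $\eta,\eta'$ are independent and identically distributed, and the expectation equals
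$$\mathbb E\Big[2\cos\eta(z)\cos\eta'(z)\,\exp\Big(2\lambda c_\epsilon\int h\sin\eta\,\sin\eta'\Big)\Big].$$
Expanding the exponential gives a sum of integrals of squares, which is nonnegative. So we may take $h=1_{[0,1]}$ and $\lambda>0$ as small as we wish.

*Step 2: the finite-range covariance.* Let $Z'_\pm=\mathbb Ee^{\pm V(\zeta)}$. These numbers do not depend on $L$ for large $L$. By (11), $Z'_\pm=e^{E_\epsilon(\pm\lambda)}\mathbb ED_\pm$, where $D_\pm$ is $D$ at coupling $\pm\lambda$.

Take $k=|\log\lambda|^{2/3}$. Then both $C_k\lambda^2$ and $e^{-ck^2}$ are $o(\lambda)$. Apply Lemma 3 with $g=0$ and with $g=\pi/a$, as in (15). Together with (9) and $\mathbb ED_+\le C$, this gives
$$\mathbb E[D_\pm1_{Q(\zeta)>k}]=o(\lambda).$$
On $\{Q(\zeta)\le k\}$, (12) shows that $D_\pm$ is $1+O(C_k\lambda^2)$ times the stochastic exponential stopped at $\sigma_k$. That exponential has mean one and bounded $L^2$ norm. Its integral over $\{Q(\zeta)>k\}$ is therefore $o(\lambda)$.

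Thus $\mathbb ED_\pm=1+o(\lambda)$, uniformly in $\epsilon$. By (9), we can fix $\lambda>0$ such that $Z'_-/Z'_+\le1-c$ for all small $\epsilon$.

*Step 3: the full covariance.* In (13), let $p=\sum_j\sigma_j$ be the total charge. Step 2 says that $\mathbf P(p\text{ odd})\ge c/2$. By (2),
$$Z(\theta)=Z'(0)\,\mathbf E\big[e^{ip\theta}e^{-Y/2}\big],\qquad Y=\langle\varrho,(G-G')\varrho\rangle\ge0.$$
Cameron–Martin, Jensen's inequality and the evenness of $V$ give
$$Z'(sG'\bar\xi)\ge Z'(0)\,e^{-s^2\langle\bar\xi,G'\bar\xi\rangle/2}.$$
Average this over the centred field $\xi$, whose variance is bounded uniformly in $L$. The result is $\mathbf Ee^{-s^2Y/2}\ge1-Cs^2$. Letting $s\to0$ gives $\mathbf EY\le 2C$. By Markov's inequality,
$$1-\frac{Z(\pi)}{Z(0)}\ge2\,\mathbf E\big[1_{p\text{ odd}}\,e^{-Y/2}\big]\ge c'>0.\qquad∎$$

**Proof of (d).** Display the dependence of $H$ and $\Omega$ on $\theta$. For $s\in\mathbb R$ put $\theta'=\theta+as/m^2$. Completing the square in the zero-mode oscillator gives, on $L^2(\Pi)$,
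$$H^\theta-s\int_{S_\beta}(\phi-\theta/a)\,du=H^{\theta'}-\frac{\beta s^2}{2m^2}.$$
Let $I_l=\int_{S_\beta\times[0,l]}(\phi-\theta/a)$. By Feynman–Kac,
$$\nu_\epsilon(e^{sI_l})=\exp\Big(l\Big[\frac{\beta s^2}{2m^2}+\mathcal E_\epsilon(\theta)-\mathcal E_\epsilon(\theta')\Big]\Big)\,\big\langle\Omega^\theta,e^{-l\bar H^{\theta'}}\Omega^\theta\big\rangle.$$
The last factor lies between $\langle\Omega^\theta,\Omega^{\theta'}\rangle^2$ and $1$. By Lemma 5, it is bounded below uniformly in $\epsilon$ and $l$.

The same formula with $2s$ gives uniform integrability, so we may let $\epsilon\to0$. We obtain
$$\lim_{l\to\infty}l^{-1}\log\nu(e^{sI_l})=\frac{\beta s^2}{2m^2}+\mathcal E(\theta)-\mathcal E(\theta+as/m^2).$$
If $\nu$ were Gaussian, the left side would be a polynomial in $s$ of degree at most two. The periodic function $\mathcal E$ would then be constant, contradicting Lemma 8. This completes the proof of the Theorem. ∎

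## 9. The generating functional of Bahns, Pinamonti and Rejzner

The functional in [BPR] includes the sharp-time momentum, so we treat it separately. In this ultraviolet finite regime the argument is essentially that of [HK].

**Corollary.** *For $a^2<4\pi$, the limit in [BPR, Theorem 5.3] exists for every $m>0$, every $\beta\in(0,\infty)$ and every real coupling. The convergence is exponentially fast.*

*Proof.* The series defining that functional is the expansion of
$$\frac{\mu_\theta(e^{V(\phi+g)})}{\mu_\theta(e^{V(\phi)})}\quad\text{at }\epsilon=0,\qquad g=G(i\,\delta_0\otimes f_1+\delta_0'\otimes f_2).$$
Here $f_1,f_2\in C_c^\infty(\mathbb R)$ and $\theta\in\{0,\pi\}$. A change of normal ordering only rescales $\lambda$.

Since $\delta>1$, the constants subtracted in (6) have bounded sum: they occur only for $n\ge2$ and have size $e^{(2-n\delta)s}$. So $E_\epsilon$ is bounded, and Proposition 4 bounds $\mu_0(e^V)$ uniformly in $\epsilon$, for every $\lambda$.

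Termwise comparison as in (13) then bounds $e^{V(\phi+g_0)}$ in every $L^p$ with $p<\infty$, for fixed $h$ and any bounded complex $g_0$. Also $V(\phi+g)$ converges in $L^2$, because $|z|^{-2\alpha}$ is locally integrable. So the ratio above is the limit of the regularized ratios.

The function $g$ is bounded. For large $|x|$ it is smooth, decays exponentially and solves $G^{-1}g=0$. Cutting it off smoothly gives $g=g_0+Gj$, with $g_0$ bounded, $j$ smooth, and both supported in a strip $|x|\le l$.

By the complex Cameron–Martin formula, the regularized ratio equals $\nu_{\epsilon,h}(F)$, where
$$F=\mathrm{const}\cdot e^{\phi(j)+V(\phi+g_0)-V(\phi)}.$$
With the second mollifier, $F$ lives in that strip and does not depend on $h$ once $L_\pm\ge l$.

Nelson's hypercontractivity [Ne] gives some $p>1$ such that
$$\|F_1(\phi(\cdot,-l))\,F_2(\phi(\cdot,l))\|_{L^p(\mu_\theta)}\le\|F_1\|_{L^2(\Pi_\theta)}\|F_2\|_{L^2(\Pi_\theta)}.$$
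Hölder's inequality, the bounds above and the boundedness of $\mathfrak e_\epsilon$ and $\mathcal E_\epsilon$ now give $\|\hat F\|\le C$, uniformly in $\epsilon$. Formula (20) and the argument following it apply unchanged. ∎

## References

[Ar] H. Araki, *Relative Hamiltonian for faithful normal states of a von Neumann algebra*, Publ. RIMS 9 (1973).

[Ba] R. Bauerschmidt, *A simple method for finite range decomposition of quadratic forms and Gaussian fields*, Probab. Theory Relat. Fields 157 (2013).

[BG] N. Barashkov, T. S. Gunaratnam, *The Markov property for $\varphi^4_3$ on the cylinder*, arXiv:2506.21466.

[Bh] D. Bhattacharya, *The marginal sine-Gordon field theory*, arXiv:2611.29024.

[BK] D. Brydges, T. Kennedy, *Mayer expansions and the Hamilton–Jacobi equation*, J. Stat. Phys. 48 (1987).

[BPR] D. Bahns, N. Pinamonti, K. Rejzner, *Equilibrium states for the massive Sine-Gordon theory in the Lorentzian signature*, J. Math. Anal. Appl. (2023), 127249; arXiv:2103.09328.

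[BR] O. Bratteli, D. W. Robinson, *Operator Algebras and Quantum Statistical Mechanics 2*, Springer.

[BRV] B. Bonnefont, H. Rajamäki, V. Vargas, *Probabilistic ultraviolet renormalization of the two-dimensional Sine-Gordon model*, arXiv:2610.32927.

[DA] E. D'Angelo, *Renormalization group bounds on Araki relative entropy*, arXiv:2609.07277.

[DH] J. Dimock, T. R. Hurd, *Sine-Gordon revisited*, Ann. Henri Poincaré 1 (2000).

[FP] J. Fröhlich, Y. M. Park, *Correlation inequalities and the thermodynamic limit for classical and quantum continuous systems*, Commun. Math. Phys. 59 (1978).

[GJ] C. Gérard, C. Jäkel, *Thermal quantum fields without cut-offs in 1+1 space-time dimensions*, arXiv:math-ph/0403048.

[GM] M. Gubinelli, S.-J. Meyer, *The FBSDE approach to sine-Gordon up to $6\pi$*, arXiv:2401.13648.

[HK] R. Høegh-Krohn, *Relativistic quantum statistical mechanics in two-dimensional space-time*, Commun. Math. Phys. 38 (1974).

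[KL] A. Klein, L. Landau, *Stochastic processes associated with KMS states*, J. Funct. Anal. 42 (1981).

[LRV] H. Lacoin, R. Rhodes, V. Vargas, *A probabilistic approach of ultraviolet renormalisation in the boundary Sine-Gordon model*, Probab. Theory Relat. Fields 185 (2023).

[Me] S.-J. Meyer, *An FBSDE construction of the sine-Gordon EQFT for $\beta^2<\frac67\,8\pi$ and perturbative renormalization in the full subcritical regime*, arXiv:2607.20632.

[Ne] E. Nelson, *The free Markoff field*, J. Funct. Anal. 12 (1973).

[NRSS] B. Nachtergaele, H. Raz, B. Schlein, R. Sims, *Lieb–Robinson bounds for harmonic and anharmonic lattice systems*, Commun. Math. Phys. 286 (2009).

[Pe] J. Pelaič, preprint (2025), as described in [BRV] and [Bh].

[Ra] A. F. Radu, *Log-Sobolev inequality for the sine-Gordon model in the subcritical regime*, arXiv:2611.01403.
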